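\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{corol}[theor]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{df}[lem]{Definition}
\numberwithin{equation}{section}

\newcommand{\out}{\mathrm{Out}(F_r)}
\newcommand{\aut}{\mathrm{Aut}(F_r)}
\newcommand{\vphi}{\varphi}
\newcommand{\veps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BB}{\mathcal B}
\newcommand{\ee}{\mathsf e}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Random Heegaard splittings of groups]{Random Heegaard splittings of groups:\\ Hyperbolic quotients from random outer automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

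\begin{abstract}
We prove that killing two free factors of $F_r$ of corank at least two, one of which has been moved by a random outer automorphism, leaves a non-elementary hyperbolic group with an aspherical presentation. This is a counterpart for $\out$ of Maher's theorem that random Heegaard splittings are hyperbolic. Hyperbolicity persists for exponentially many independent random images of the relators of any torsion-free non-elementary hyperbolic quotients of $F_r$.
\end{abstract}

\maketitle

\section{Introduction}

A random mapping class is pseudo-Anosov \cite{Riv,Mah11}, and its invariant foliations have the simplest possible singularities \cite{GM}. Both facts have analogues for the free group $F_r$. A random element of $\out$ is fully irreducible \cite{Riv}, and its mapping torus is hyperbolic \cite{TT}. Kapovich, Maher, Pfaff, and Taylor showed that its attracting tree is trivalent and nongeometric \cite{KMPT1}, and that the same holds for the tree to which the random walk converges \cite{KMPT2}.

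A random mapping class can also be used to glue two handlebodies. Dunfield and Thurston \cite{DT} proposed this as a model of a random $3$-manifold and conjectured that the result is hyperbolic. Maher \cite{Mah10} proved the conjecture using Hempel's distance criterion \cite{Hem} and geometrization. Feller, Sisto, and Viaggi \cite{FSV} later gave a proof using Kleinian groups instead of Ricci flow.

In this paper we prove the corresponding theorem for $\out$. The role of a handlebody is played by a free factor, as in Stallings' splitting homomorphisms \cite{Sta}. Call an isomorphism $Q\cong F_r/\nc{A,A'}$, where $A$ and $A'$ are free factors, a \emph{Heegaard splitting} of the group $Q$. Every finitely presented group has one: for $Q=\langle x_1,\dots,x_k\mid u_1,\dots,u_l\rangle$, add generators $y_1,\dots,y_l$ and take $A=\langle y_1,\dots,y_l\rangle$ and $A'=\langle y_1u_1,\dots,y_lu_l\rangle$. Moving $A'$ by a random walk on $\out$ therefore gives a model of a random finitely presented group.

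Neither of the usual approaches applies to this model. There is no geometrization theorem to invoke. The hyperbolicity theorems for random groups \cite{Gro,Ols92,Oll} concern relators that carry a definite amount of randomness per letter, whereas ours have exponential length and are determined by $n$ random choices. We know of no earlier proof even that these groups are infinite when $\operatorname{rank}A+\operatorname{rank}A'\ge r$.

\subsection{Main results}
Throughout, $r\ge3$ and $X=\{x_1,\dots,x_r\}$ is a basis of $F_r$. A probability measure $\mu$ on $\out$ is \emph{ample} if its support is finite and generates, as a semigroup, a finite index subgroup of $\out$. We write $w_n=g_1\cdots g_n$ for the associated random walk. A finite set $R\subset F_r\setminus\{1\}$ is \emph{admissible} if $\langle X\mid R\rangle$ is a torsion-free non-elementary hyperbolic group. For example, a basis of a free factor of rank at most $r-2$ is admissible.

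\begin{theor}\label{T:main}
Fix finitely many admissible sets and finitely many ample measures. There is $c>0$ such that the following holds for all large $n$. Let $1\le m\le e^{cn}$, choose $R_1,\dots,R_m$ among the sets and $\mu_1,\dots,\mu_m$ among the measures, and let $\vphi_1,\dots,\vphi_m$ be independent with $\vphi_i$ distributed according to $\mu_i^{*n}$. Then, with probability at least $1-e^{-cn}$, the presentation
\[ Q=\langle X\mid \vphi_1(R_1),\dots,\vphi_m(R_m)\rangle \]
has the following properties:
\begin{enumerate}
\item $Q$ is a non-elementary hyperbolic group;
\item every word of length $\ell$ which is trivial in $Q$ is a product of at most $e^{-cn}\ell$ conjugates of the relators and their inverses;
\item if every $\langle X\mid R_i\rangle$ is aspherical, then so is this presentation. In that case $Q$ is torsion-free and $\chi(Q)=1-r+\sum_i|R_i|$.
\end{enumerate}
\end{theor}

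The case of two sets of relators gives the hyperbolicity of random splittings.

\begin{corol}\label{C:heeg}
Let $\mu$ be ample and let $R,R'$ be admissible. There is $c>0$ such that, for large $n$, the group $\langle X\mid R,w_n(R')\rangle$ is non-elementary hyperbolic with probability at least $1-e^{-cn}$. If $R,R'$ are bases of free factors $A,A'$ of rank at most $r-2$, then with the same probability this presentation of $F_r/\nc{A,w_n(A')}$ is also aspherical.
\end{corol}

The rank hypothesis is sharp, since killing a free factor of rank $r-1$ leaves a cyclic group. Theorem~\ref{T:main} also shows that one can kill $e^{cn}$ random primitive elements of $F_r$ and still have an infinite hyperbolic group. An exponential bound on $m$ is necessary. Indeed, if the support of $\mu$ contains the identity and the permutations of $X$, then for large $C$ a sample of $e^{Cn}$ random primitive elements $w_n(x_1)$ is very likely to contain conjugates of all the $x_j$.

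The next consequence concerns the \emph{product replacement walk} \cite{Cel}. At each step it multiplies a random entry of a tuple, on a random side, by another random entry or its inverse.

\begin{corol}\label{C:pra}
Run the product replacement walk for $n$ steps from a generating $r$-tuple of a torsion-free non-elementary hyperbolic group $H$. There is $c>0$ such that, for large $n$ and with probability at least $1-e^{-cn}$, the resulting tuple satisfies no nontrivial relation of length less than $e^{cn}$, and the quotient of $H$ by any $r-2$ of its entries is non-elementary hyperbolic.
\end{corol}

Our estimates also give a new property of the random trees studied in \cite{KMPT2}. It is an analogue of Kerckhoff's theorem that the Masur domain of a handlebody has full measure \cite{Ker}.

\begin{theor}\label{T:tree}
Let $\mu$ be ample and let $\nu$ be its hitting measure on the boundary of Outer space. For $\nu$-almost every tree $T$, and every normal subgroup $N\ne1$ with $F_r/N$ torsion-free non-elementary hyperbolic,
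\[ \inf\{\|g\|_T : 1\ne g\in N\}>0. \]
\end{theor}

Such a tree has dense orbits, so the corresponding infimum over all of $F_r$ is zero.

\subsection{Key ingredients}
The proof has three parts. The first is a combination theorem (Proposition~\ref{p:comb}), which allows arbitrarily long pieces \emph{within} each set of relators. It requires only that each set have a very small isoperimetric constant and that pieces \emph{between} different sets be short.

The second and main part shows that a random automorphism makes the isoperimetric constant of $\langle X\mid R\rangle$ exponentially small (Proposition~\ref{p:iso}). We construct finitely many explicit automorphisms, called blocks, whose images consist mostly of \emph{coded words}. Two coded words that fellow travel in the quotient group must agree letter for letter. This is similar to Moss\'e's recognizability for substitutions \cite{Mos}. It holds with constants independent of the marking of the quotient, and that uniformity lets us use a block in the middle of a random product.

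The third part finds such a block in a position that suits both the past and the future of the walk (Lemma~\ref{l:split}). We use the decomposition of a convolution power employed by Gou\"ezel \cite{Gou}.

\subsection{Further questions}
We do not determine the critical exponential rate for $m$, and we obtain torsion-freeness only in the aspherical case. It is also natural to ask whether $F_r/\nc{A,w_n(A')}$ is one-ended when both factors are nontrivial, whether its rank is $r-\max(\operatorname{rank}A,\operatorname{rank}A')$, and whether it is cubulated.

\section{Pictures and planar surfaces}

We write $|g|$ for word length and $\|g\|$ for stable translation length. In $F_r$ both refer to $X$, and $\|g\|$ is the cyclically reduced length. We use the basic theory of hyperbolic spaces and groups \cite{BH} freely. In particular, in a torsion-free hyperbolic group the centralizer of a nontrivial element is cyclic and malnormal, and nontrivial elements have translation length bounded away from zero.

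\subsection{Area}
Let $\Gamma$ be the rose on $X$. Let $Y$ be a CW complex with $1$-skeleton $\Gamma$, whose $2$-cells are attached along nontrivial cyclically reduced words. A \emph{planar map} is a map $f\colon(\Sigma,\partial\Sigma)\to(Y,\Gamma)$, where $\Sigma$ is a compact connected planar surface with $h(f)\ge1$ boundary components. If the boundary components represent the conjugacy classes of $u_1,\dots,u_h\in F_r$, we set $\ell(f)=\sum\|u_j\|$.

After a homotopy, $f$ is described by a \emph{picture} (see \cite{BP}). This consists of disjoint discs, called \emph{vertices}, each mapped onto a $2$-cell, and of disjoint arcs and circles, which are the preimages of the midpoints of the edges of $\Gamma$. Let $\Area(f)$ be the least number of vertices in a picture homotopic to $f$ as a map of pairs. A homotopy of the boundary within $\Gamma$ can be carried out in a collar without creating vertices. So we may prescribe the boundary words within their conjugacy classes, and then use only homotopies rel boundary.

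For an admissible $R$, write $N=\nc R$, $H=F_r/N$, and $\pi\colon F_r\to H$. Let $B$ be a $K(H,1)$ whose $2$-skeleton is the presentation complex, and let $Z$ be the Cayley graph of $H$ with respect to $X$. For $\vphi\in\aut$, reattach the higher cells of $B$ to $\Gamma$ through a map representing $\vphi$. This gives an aspherical complex $B^\vphi$ whose $2$-skeleton is the presentation complex of $\langle X\mid\vphi(R)\rangle$. The resulting homotopy equivalence $(B,\Gamma)\to(B^\vphi,\Gamma)$ preserves area and replaces each boundary class $u_j$ by $\vphi(u_j)$.

We need two standard bounds on families of disjoint, essential, pairwise non-isotopic arcs. On a sphere with $K\ge3$ marked points, such a family joining marked points has at most $3K-6$ members. On a planar surface with $K$ points deleted from its boundary, at least one from each component, such a family has at most $5K$ members, as one sees by doubling.

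\subsection{Long parallel segments}
The next two lemmas adapt Ol'shanskii's arguments on polygons and minimal cuts \cite{Ols93}. Arenas and Wise \cite{AW} proved linear isoperimetric inequalities for each fixed topological type of surface. We need to control orientations and the dependence on the number of boundary components, so we give proofs.

\begin{lem}\label{l:poly}
For each $\delta$ there is $C$ with the following property. Let $L\ge C$, and suppose that a geodesic polygon with $K$ sides in a $\delta$-hyperbolic space has perimeter greater than $CLK$. Then two distinct sides contain \emph{opposed} segments of length $L$. That is, they contain segments $[a,b]$ and $[a',b']$, oriented along the polygon, with $\dist(a,b'),\dist(b,a')\le C$.
\end{lem}

\begin{proof}
Implied constants depend only on $\delta$. If $K\le100$, triangulate the polygon by diagonals and compose the identifications given by the comparison tripods. This partitions the perimeter into pairs of opposed segments, with at most one pair for any two sides.

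If $K>100$, divide the polygon into four arcs with at least $\lfloor K/4\rfloor$ sides each. Some two opposite sides of the geodesic quadrilateral on the division points come within $O(1)$ of each other, and each side lies within $O(\log K)$ of the corresponding arc. So a chord of length $O(\log K)$ cuts the polygon into two. Each has at most $4K/5$ sides, and together they have at most $K+4$.

Repeat until every polygon has at most $100$ sides. For $x\ge100$, no two of the polygons that arise with between $x$ and $5x/4$ sides are nested, apart from the endpoint values, so there are $O(K/x)$ of them. Summing over a geometric sequence of values of $x$ shows that the number of chords and their total length are both $O(K)$.

The small polygons now give $O(K)$ pairs of opposed segments, and the pairs involving a chord have total length $O(K)$. So for large $C$ some pair of length at least $L$ lies in the original sides. Since $L$ is large, the two segments cannot lie in the same geodesic side.
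\end{proof}

\begin{lem}\label{l:planar}
For admissible $R$ there is a constant $C_R$ such that every planar map $f\colon\Sigma\to B$ satisfies the following.
\begin{enumerate}
\item $\Area(f)\le C_R(\ell(f)+h(f))$.
\item Suppose that $\partial\Sigma$ is divided into $K$ sides, with a division point on each component, and that each side is mapped to an edge path lifting to a geodesic of $Z$. Suppose that $L\ge C_R$ and that the sides have total length greater than $C_RLK$. Then $\Sigma$ contains an embedded rectangle meeting $\partial\Sigma$ exactly in its two horizontal edges. Each horizontal edge lies in a side and has length at least $L$. The image of each vertical edge is homotopic, rel endpoints, to a path of length at most $C_R$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that a simple closed curve with boundary components on both sides has null-homotopic image. Cutting along it and capping off gives two planar maps with fewer boundary components, and $\Area(f)$ is at most the sum of their areas. In (2), one of the two maps satisfies the hypothesis, and its rectangle can be isotoped off the cap. By induction on $h=h(f)$, we may therefore assume that there is no such curve.

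A \emph{cut} consists of a graph $\Theta\subset\Sigma$ containing $\partial\Sigma$, with complement an open disc, and a map homotopic to $f$ rel boundary that sends the edges of $\Theta$ to edge paths. Choose a cut for which the total length of the interior edges is least. Prune its leaves and erase its interior vertices of valence two. Collapsing each boundary component turns $\Theta$ into a tree, so there are at most $2h$ interior edges. By minimality they are mapped to geodesics.

Cutting along $\Theta$ gives a disc $\Delta$, whose boundary lifts to a polygon in $Z$. Each interior edge $\ee$ gives two sides $\ee^+,\ee^-$ of this polygon. Choose $\delta_1$ so that each vertex on one of two opposed segments is within $\delta_1$ of a vertex on the side containing the other.

\begin{claim}
There is $L_0=L_0(R)$ such that no segment of length $L_0$ in a side $\ee^\pm$ is opposed to a segment of another side.
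\end{claim}

Suppose that $I\subset\ee^+$ is such a segment. Any arc across $\Delta$ can be added to the cut, and mapped to a geodesic between the lifts of its endpoints. If the other side is not $\ee^-$, add an arc of length at most $\delta_1$ from the middle of $I$ to that side. The arc divides $\Delta$ into two discs, and it divides $\ee$ into two parts, one of which separates these discs. Deleting that part gives a shorter cut, provided that $L_0>2\delta_1+2$.

Suppose now that the other side is $\ee^-$, and parametrize $\ee$ by length. For each integer $t\in I$ there is $t'$ with $\dist(\ee^+(t),\ee^-(t'))\le\delta_1$. If $|t-t'|>\delta_1$, we add the corresponding arc and delete the part of $\ee$ between $t$ and $t'$, again shortening the cut. Hence $\dist(\ee^+(t),\ee^-(t))\le2\delta_1$ for all such $t$.

An arc in $\Delta$ from $\ee^+(t)$ to $\ee^-(t)$ closes up to a simple curve $c_t$ that meets $\Theta$ once, and so has boundary components on both sides. The element $\zeta\in H$ taking $\ee^+$ to $\ee^-$ is therefore nontrivial. For each $u\in H$, the set $\{x:x^{-1}\zeta x=u\}$ is either empty or a union of $[C_H(u):\langle u\rangle]$ orbits of $\langle\zeta\rangle$. So the vertices moved at most $2\delta_1$ by $\zeta$ lie in a number of $\langle\zeta\rangle$-orbits bounded in terms of $R$. For large $L_0$ we find $t_1<t_2$ in $I$ with $\ee^+(t_2)=\zeta^j\ee^+(t_1)$. The image of $\ee[t_1,t_2]$ is then homotopic to that of $c_{t_1}^j$. Applying a power of the Dehn twist about $c_{t_1}$ to $\Theta$ shortens $\ee$ and leaves the other edges unchanged. This proves the claim.

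For (1), take the boundary words cyclically reduced and treat each letter as a side, which is degenerate if the letter is trivial in $H$. The polygon has $O(\ell(f)+h)$ sides and no long opposed segments. By Lemma~\ref{l:poly}, its perimeter is $O(\ell(f)+h)$. Fill $\Delta$ using the linear isoperimetric inequality in $H$. As $B$ is aspherical, this does not change the homotopy class.

For (2), the polygon has at most $K+8h\le9K$ sides. Lemma~\ref{l:poly} gives opposed segments of length $2L$, and by the claim both come from $\partial\Sigma$. Trim them and join their ends by two disjoint arcs in $\Delta$.
\end{proof}

\section{Adapted bases and coded words}\label{s:code}

In this section $H$ is any torsion-free non-elementary hyperbolic group with a fixed word metric. For an epimorphism $\rho\colon F_r\to H$, set
\[ D(\rho)=\min_{h\in H}\ \max_{x\in X}|h\rho(x)h^{-1}|\ \ge1 . \]
Taking $H=F_r$ defines $D(\vphi)$ for $\vphi\in\out$. Note that $D(\rho\vphi)\le D(\rho)D(\vphi)$.

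\subsection{Adapted bases}
We write ordered bases of $F_r$ as $b=(v,y_1,\dots,y_{r-1})$.

\begin{df}
The basis $b$ is \emph{$\lambda$-adapted} to $\rho$ if $\|\rho(v)\|\ge\lambda D(\rho)$ and no $\rho(y_i)$ commutes with $\rho(v)$.
\end{df}

\begin{lem}\label{l:bases}
There are a finite list $\BB$ of ordered bases and constants $q,\lambda>0$ such that a uniformly random $b\in\BB$ satisfies the following.
\begin{enumerate}
\item For every epimorphism $\rho\colon F_r\to H$, the basis $b$ is $\lambda$-adapted to $\rho$ with probability at least $4q$.
\item For every $\theta\in\aut$, we have $\|\theta(y_2)\|\ge\lambda D(\theta)$ with probability at least $1-q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal V$ consist of the primitive elements $x_i$ and $x_ix_j$ with $i\ne j$. Let $S$ be a finite set of isometries of a geodesic $\delta$-hyperbolic space. Breuillard and Fujiwara \cite[Theorem 1.4]{BF} show that $\inf_x\max_{s\in S}\dist(x,sx)$ exceeds the largest of the numbers $\|s\|$ and $\frac12\|st\|$, for $s,t\in S$, by at most $O(\delta)$. Since nontrivial translation lengths in $H$ are bounded below, there is $\lambda_0>0$ such that
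\begin{equation}\label{e:serre}
\max_{v\in\mathcal V}\|\rho(v)\|\ge\lambda_0D(\rho)\qquad\text{for all }\rho .
\end{equation}
We choose $\lambda_0$ to work for $F_r$ as well. Complete a maximizing $v$ to a basis using elements of $X$. Since $H$ is non-abelian, some $\rho(y_j)$ does not commute with $\rho(v)$. Replace $y_i$ by $y_iy_j$ whenever $\rho(y_i)$ does commute with $\rho(v)$. Thus there is a finite set $\BB_0$ containing a $\lambda_0$-adapted basis for every $\rho$. Put $J=4|\BB_0|$ and $q=1/J$.

Let $W$ be the set of entries $y_2$ of the bases in $\BB_0$. Let $\mathcal Z$ be the compact subset of compactified Outer space consisting of the trees in which some element of $W$ is elliptic. Choose an atoroidal fully irreducible $\psi$. Its attracting and repelling trees are free, so they lie outside $\mathcal Z$. By Levitt and Lustig \cite{LL}, the iterates of $\psi$ converge to the attracting tree uniformly on compact sets that miss the repelling tree. After replacing $\psi$ by a power, the sets $\mathcal Z\psi^{-j}$ are therefore pairwise disjoint. So for $y,y'\in W$ and $1\le j<j'\le J$, the continuous function
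\[ T\mapsto\big(\|\psi^j(y)\|_T+\|\psi^{j'}(y')\|_T\big)\big/\max_{v\in\mathcal V}\|v\|_T \]
is positive on compactified Outer space, and hence bounded away from zero. Apply this to the tree with length function $\|\theta(\cdot)\|$ and use \eqref{e:serre}. For small $\lambda$, and for each $\theta$, there is at most one $j\le J$ such that $\|\theta\psi^j(y)\|<\lambda D(\theta)$ for some $y\in W$.

Let $\BB$ be the list of the bases $\psi^j(b)$ with $1\le j\le J$ and $b\in\BB_0$. Then (2) holds. For each $j$, some $b\in\BB_0$ is $\lambda_0$-adapted to $\rho\psi^j$, and $D(\rho\psi^j)\ge D(\rho)/D(\psi^{-j})$. After decreasing $\lambda$, this gives (1).
\end{proof}

\subsection{Markers}
We recall bounded cancellation \cite[Lemma 3.1]{GJLL}. Consider the map from the Cayley tree of a basis $b$ to the Cayley tree of another basis that is induced by an automorphism $\theta$. The image of any segment lies within distance $\beta=\sum_{y\in b}|\theta(y)|$ of the segment joining the images of its endpoints.

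\begin{lem}\label{l:marker}
The following holds for all sufficiently large $k$. Let $y$ be an entry of $b\in\BB$, and suppose that $\|\theta(y)\|\ge\lambda D(\theta)$. If a cyclically reduced word $g$ in the basis $b$ contains $j$ disjoint subwords of the form $y^{\pm k}$, then $\|\theta(g)\|\ge jD(\theta)$.
\end{lem}

\begin{proof}
Conjugate $\theta$ so that it realizes $D(\theta)$. Then $\beta\le CD(\theta)$, where $C$ depends only on $\BB$. The word $g^t$ is a reduced product of $tj$ words $y^{\pm k}$ and $tj+1$ other words. Each of the $2tj$ junctions loses at most $2\beta$, so $|\theta(g^t)|\ge tj(k\lambda-4C)D(\theta)$. Take $k\lambda\ge4C+1$, divide by $t$, and let $t\to\infty$.
\end{proof}

\subsection{Blocks}
Let $d\ge1$ be an integer, to be specified in \S\ref{s:walk}. Fix a multiple $k$ of $d$ satisfying Lemma~\ref{l:marker}, and let $p\ge k$ be a multiple of $d$. For $b\in\BB$, put $\mathcal Y=\{y_1^{\pm1},\dots,y_{r-1}^{\pm1}\}$ and choose a bijection
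\[ \xi\colon\mathcal Y\to\{2p,4p,8p,\dots,2^{2r-2}p\}. \]
Define two automorphisms, each fixing the letters not mentioned:
\[ \tau_1(v)=y_2^ky_1^d\,v\,y_1^dy_2^k,\qquad \tau_2(y)=v^{-\xi(y)}\,y\,v^{\xi(y^{-1})}\quad(y\in\mathcal Y). \]
The \emph{block} associated to $b$ is $\sigma_b=\tau_2\tau_1$. It is a product of three $d$-th powers.

\begin{df}
A word in the basis $b$ is \emph{coded} if it is a subword of a word
\[ z_0v^{a_1}z_1v^{a_2}\cdots v^{a_j}z_j,\qquad z_i\in\mathcal Y,\quad z_i\ne z_{i-1}^{-1},\quad \big|a_i-\big(\xi(z_{i-1}^{-1})-\xi(z_i)\big)\big|\le1 . \]
A \emph{run} is a maximal power of $v$ in a coded word. It is \emph{full} if it has a letter of $\mathcal Y$ on each side.
\end{df}

Coded words are reduced. Single letters are coded, and so are inverses of coded words. A full run has at least $2p-1$ letters. The differences $2^i-2^j$ with $i\ne j$ are all distinct, so \emph{full runs flanked by different ordered pairs of letters have exponents that differ by at least $2p-2$}.

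\begin{lem}\label{l:block}
There is $C$ with the following property. If a reduced word $g$ in the basis $b$ does not contain $y_2^{\pm k}$, then $\sigma_b(g)=v^auv^{a'}$, where $u$ is coded and $|a|,|a'|\le C$. If $g$ contains at most $j$ disjoint subwords $y_2^{\pm k}$, then $\sigma_b(g)$ is a product of at most $C(j+1)$ coded words.
\end{lem}

\begin{proof}
Suppose that $g$ does not contain $y_2^{\pm k}$. A subword $v^{\epsilon}u'v^{\epsilon'}$ of $g$, with $\epsilon,\epsilon'=\pm1$ and $u'$ a word in $\mathcal Y$, contributes $y_2^{\epsilon k}u'y_2^{\epsilon'k}$ to $\tau_1(g)$. This contribution is nontrivial, since otherwise $u'$ is $y_2^{\pm2k}$ or $g$ is not reduced. Its reduced form begins and ends with $y_2^{\pm1}$, since the powers of $y_2$ in $u'$ are shorter than $k$. The two ends of $g$ behave in the same way.

Thus every $v^{\pm1}$ in the reduced form of $\tau_1(g)$ occurs inside $(y_1vy_1)^{\pm1}$, and erasing the letters $v^{\pm1}$ leaves a reduced word in $\mathcal Y$. Applying $\tau_2$ gives the first statement. For the second, cut $g$ along a maximal family of disjoint subwords $y_2^{\pm k}$.
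\end{proof}

\subsection{Coded paths}
Suppose that $b\in\BB$ is $\lambda$-adapted to $\rho$, and conjugate $\rho$ so that it realizes $D=D(\rho)$. Let $\dist_\rho$ be the metric of the Cayley graph divided by $D$. Since $D\ge1$, this metric is hyperbolic with a constant independent of $\rho$. A \emph{coded path} is a coded word together with the sequence of points $h\rho(u)$, where $h\in H$ is fixed and $u$ runs through the prefixes of the word.

\begin{lem}\label{l:recog}
The following hold, with all constants independent of $\rho$ and $b$.
\begin{enumerate}
\item There is $C_0$ such that, for all large $p$, coded paths are $C_0$-quasigeodesics for $\dist_\rho$.
\item Given $\kappa$, for all large $p$ there is $L$ with the following property. Suppose that two coded paths have $\kappa$-close initial points and $\kappa$-close terminal points, and that one of them has more than $2L$ letters. Then the two become identical, as words and as sequences of points, after at most $L$ letters are deleted from each end of each.
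\end{enumerate}
\end{lem}

\begin{proof}
Call a constant \emph{uniform} if it is independent of $\rho$, $b$, and $p$. Put $g=\rho(v)$, and let $E$ be the centralizer of $g$. Each letter of $b$ moves a uniformly bounded distance $C_1$, and $\dist_\rho(1,g^i)\ge\lambda|i|$. So $i\mapsto g^i$ is a uniform quasigeodesic, and it stays uniformly close to a geodesic line $\gamma$. We first show:
\begin{itemize}
\item[$(*)$] For each $\kappa'$ there is a uniform $M$ such that, if $M$ consecutive points of $h\langle g\rangle$ lie within $\dist_\rho$-distance $\kappa'$ of $h'\langle g\rangle$, then $hE=h'E$.
\end{itemize}
To see this, return to the unscaled metric, with hyperbolicity constant $\delta\ge1$. The lines $h\gamma$ and $h'\gamma$ are $O(\delta)$-close along segments of length at least $(\lambda M-C)D$, for a uniform $C$. Up to an error $O(\delta)$, the $i$-th powers of $g_1=hgh^{-1}$ and $g_2=h'gh'^{-1}$ translate these lines by $i\|g\|\le iC_1D$. So, for a suitable choice of sign, the elements $g_1^{\pm i}g_2^i$ with $0\le i\le(\lambda M-C)/3C_1$ all move one point by $O(\delta)$. For large $M$ two of them coincide. Then $g_1$ and $g_2$ have a common nontrivial power, and $hE=h'E$ by malnormality.

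Each run of a coded path lies in a coset $hE$, which we call its \emph{support}. Consecutive runs have different supports, because $\rho(z)\notin E$ for $z\in\mathcal Y$. By $(*)$, the Gromov products at the junctions between runs are uniformly bounded. So subpaths meeting at most two runs are uniform quasigeodesics. Full runs have at least $2p-1$ letters, and (1) follows from the local-to-global property of quasigeodesics.

In (2), the paths can be parametrized monotonically so as to stay within a uniform distance $\kappa'$. Take $M$ from $(*)$, and take $p$ much larger than $M$. Let $I$ be a full run of the first path, and let $S$ be the corresponding subpath of the second. Every run that meets $S$ in at least $M$ points has the same support as $I$. These runs are consecutive, so there is at most one. Hence $S$ lies in a single run $I'$, apart from at most $M+1$ letters at each end.

If $I$ is not among a bounded number of runs at the ends of its path, then $I'$ is full. The same argument with the paths exchanged then shows that $I$ and $I'$ have $\kappa''$-close endpoints, for a uniform $\kappa''$. For large $p$, this pairing takes consecutive runs to consecutive runs.

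Say that $I$ goes from $h$ to $hg^a$ and $I'$ goes from $hx$ to $hxg^{a'}$, where $x\in E$. Both $x$ and $xg^{a'-a}$ are within $\kappa''$ of $1$, so $|a-a'|\le2\kappa''/\lambda$. For large $p$, the runs $I$ and $I'$ are therefore flanked by the same letters.

Now consider two consecutive paired runs. In both paths they are separated by the same letter $z$, read from points $h$ and $h'$ respectively. Comparing supports gives $hE=h'E$ and $h\rho(z)E=h'\rho(z)E$. Hence
\[ h^{-1}h'\in E\cap\rho(z)E\rho(z)^{-1}=\{1\}. \]
So, away from their ends, the two paths read the same letters of $\mathcal Y$ from the same points. The intervening exponents also agree, since $g$ has infinite order. Finally, runs have length bounded in terms of $p$, so the discarded ends have bounded length.
\end{proof}

\section{The area bound for coded boundary words}

Let $R$ be admissible, and apply \S\ref{s:code} to $H=F_r/\nc R$. By Lemma~\ref{l:recog}(1), there is $\kappa_0$, independent of $p$, such that a coded path and a geodesic with the same endpoints correspond monotonically within $\dist_\rho$-distance $\kappa_0$. We now fix $p$ and $L$ so that Lemma~\ref{l:recog} holds with $\kappa=2\kappa_0+C_R$. We take $L$ large enough that a closed coded path has at most $L$ letters.

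The point of the next proposition is that the bound does not involve the lengths of the coded words.

\begin{prop}\label{p:coded}
There is $C$ with the following property. Let $\alpha\in\aut$, and let $b\in\BB$ be $\lambda$-adapted to $\pi\alpha$. Let $f\colon\Sigma\to B$ be a planar map with boundary classes $\alpha(u_1),\dots,\alpha(u_h)$, where $u_j$ is a product of $K_j\ge1$ coded words. Then
\[ \Area(f)\le C\,D(\alpha)\,K,\qquad\text{where }K=\sum K_j . \]
\end{prop}

\begin{proof}
Compose $\alpha$ with an inner automorphism so that $\rho=\pi\alpha$ realizes $D(\rho)$. Divide $\partial\Sigma$ by $K$ corners into sides labelled by the coded words, and let $f$ map each letter $y$ to the loop $\alpha(y)$. The sides then lift to coded paths.

A \emph{band} is an embedded rectangle that avoids the corners, meets $\partial\Sigma$ exactly in its horizontal edges, and has the following properties. Each horizontal edge is a union of letters of one side. The two horizontal edges spell the same word across the rectangle. The vertical edges are mapped to null-homotopic loops. The \emph{width} of a band is the length of its word. Choose a family of disjoint bands that maximizes
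\[ \sum(\text{width}-2L-1). \]
Every band of the family has width at least $2L+1$.

No band of the family cuts off a disc without corners, as that would give a closed coded path with more than $L$ letters. Suppose that two bands are parallel in the complement of the corners. The rectangle spanned by their parallelism class has as horizontal edges two coded paths with the same endpoints. By Lemma~\ref{l:recog}(2), it contains a single band whose width is at least the total width of the class minus $2L$. Replacing the class by this band increases the sum, a contradiction. Hence there are at most $5K$ bands.

Since $B$ is aspherical, we may homotope $f$ rel boundary to be constant along the vertical segments of each band. The bands then have no area. Let $\Sigma'$ be a complementary piece. Its boundary is divided into $K'$ sides, which are parts of the old sides or vertical edges carrying the empty word. The numbers $K'$ add up to at most $21K$.

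We claim that $\partial\Sigma'$ has at most $C'K'$ letters, for a constant $C'$. Otherwise, homotope each side to a geodesic. By Lemma~\ref{l:recog}(1), the total length is at least $(C'/C_0-C_0)K'D(\rho)$. Given any $L'$, if $C'$ is large enough then Lemma~\ref{l:planar}(2) provides a rectangle with horizontal edges of length at least $L'D(\rho)$. The corresponding coded paths have $\kappa$-close endpoints. For large $L'$, Lemma~\ref{l:recog}(2) gives a band of width greater than $2L+1$ in $\Sigma'$, disjoint from the family. This contradicts maximality and proves the claim.

It follows that $\ell(f|_{\Sigma'})\le C''D(\alpha)K'$, while $h(f|_{\Sigma'})\le K'$. Apply Lemma~\ref{l:planar}(1) to each piece and add.
\end{proof}

\section{Random walks and isoperimetry}\label{s:walk}

Let $\mu$ be ample. The reflected measure $\check\mu(g)=\mu(g^{-1})$ is also ample, and $w_n^{-1}$ has distribution $\check\mu^{*n}$. In this section $C$ and $c$ denote positive constants that may change from line to line.

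Choose $l_0$ with $\mu^{*l_0}(1)>0$. The supports of the measures $\mu^{*jl_0}$ increase with $j$. Their union is a semigroup containing the $l_0$-th power of every element of a finite index subgroup. So there is $d\ge2$ such that this union contains all $d$-th powers in $\out$, and we use this $d$ to define the blocks. Consequently, \emph{any finite set of products of $d$-th powers lies in the support of a single convolution power of $\mu$}.

\subsection{Finding a block}

\begin{lem}\label{l:drift}
There is $\eta>0$ such that $D(w_n)\ge e^{\eta n}$ with probability at least $1-Ce^{-cn}$.
\end{lem}

\begin{proof}
Project the walk to $GL_r(\mathbb Z)$. The $d$-th powers of two opposite elementary matrices freely generate a free group. Some convolution power of the projected measure dominates a positive multiple of the uniform measure on these two matrices and their inverses. By Kesten's theorem \cite{Kes}, that power has norm less than one on $\ell^2(GL_r(\mathbb Z))$. So each matrix has probability at most $Ce^{-cn}$ at time $n$. The entries of the matrix of $w_n$ are bounded by $D(w_n)$, and there are at most $(2e^{\eta n}+1)^{r^2}$ matrices with entries bounded by $e^{\eta n}$. Take $\eta$ small.
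\end{proof}

\begin{lem}\label{l:split}
Let $H$, $\BB$, and the blocks be as in \S\ref{s:code}. There are $C,c>0$ such that the following holds for every epimorphism $\pi\colon F_r\to H$ and all $1\le s\le n$. With probability at least $1-Ce^{-cs}$, the class $w_n$ is represented by $\alpha\sigma_b\theta$, where $b\in\BB$ and:
\begin{enumerate}
\item $|\alpha^{\pm1}(x)|\le e^{Cs}$ for all $x\in X$;
\item $b$ is $\lambda$-adapted to $\pi\alpha$;
\item $\|\theta^{-1}(y_2)\|\ge\lambda D(\theta^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
For some $l$ and $\epsilon>0$ we can write $\mu^{*l}=\epsilon\mu'+(1-\epsilon)\mu''$, where $\mu'$ is the distribution of $\sigma_b$ for a uniformly random $b\in\BB$. Group the first $l\lfloor s/l\rfloor$ steps into packets of length $l$. Generate each packet by first tossing an $\epsilon$-coin to choose between $\mu'$ and $\mu''$. Condition on the coins, on the packets drawn from $\mu''$, and on all later steps. Then
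\[ w_n=h_0\sigma_{b_1}h_1\cdots\sigma_{b_j}h_j, \]
where the $h_t$ are fixed and the $b_t$ are independent and uniform in $\BB$. Outside an event of probability $Ce^{-cs}$, we have $j\ge\epsilon s/2l$.

Let $\alpha_t$ and $\theta_t$ be the products to the left and to the right of $\sigma_{b_t}$. Condition (1) holds for $\alpha_t$, using fixed lifts to $\aut$ of the support of $\mu$. Given $b_1,\dots,b_{t-1}$, condition (2) holds at $t$ with probability at least $4q$, by Lemma~\ref{l:bases}(1). Given $b_{t+1},\dots,b_j$, condition (3) fails at $t$ with probability at most $q$, by Lemma~\ref{l:bases}(2).

Apply the Azuma--Hoeffding inequality twice, once with $t$ increasing and once with $t$ decreasing. With probability at least $1-2e^{-q^2j/2}$, condition (2) holds for at least $3qj$ indices and condition (3) fails for at most $2qj$ indices. Both then hold at some index.
\end{proof}

\subsection{One set of relators}

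\begin{prop}\label{p:iso}
Let $R$ be admissible and let $\vphi=w_n$. There are $C,c>0$ such that, for all $1\le s\le n$, the following hold with probability at least $1-Ce^{-cs}$:
\begin{enumerate}
\item $\|\vphi(g)\|\ge e^{-Cs}D(\vphi)$ for every nontrivial $g\in\nc R$;
\item $\Area(f)\le e^{Cs}\big(h(f)+\ell(f)/D(\vphi)\big)$ for every planar map $f$ to $B^\vphi$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma~\ref{l:split} to $\check\mu$ and $\pi\colon F_r\to F_r/\nc R$, and write $\vphi^{-1}=\alpha\sigma_b\theta$. By submultiplicativity,
\begin{equation}\label{e:D}
D(\theta^{-1})\ge e^{-Cs}D(\vphi).
\end{equation}
For $g\in F_r$, let $g'$ be a cyclically reduced word in the basis $b$ conjugate to $\sigma_b^{-1}\alpha^{-1}(g)$. Then $g$ is conjugate to $\alpha\sigma_b(g')$, and $\vphi(g)$ is conjugate to $\theta^{-1}(g')$.

For (1), let $1\ne g\in\nc R$, and suppose that $(g')^j$ does not contain $y_2^{\pm k}$. By Lemma~\ref{l:block}, $\sigma_b(g')^j=v^auv^{a'}$ with $u$ coded and $a,a'$ bounded. This element has length at least $j$ in the basis $b$, and it lies in the kernel of $\pi\alpha$. So a coded path labelled $u$ has at least $j-C$ letters, and its endpoints are a bounded distance apart in the rescaled metric. Lemma~\ref{l:recog}(1) bounds $j$. Thus, for a constant $j_0$, the word $(g')^{j_0}$ contains $y_2^{\pm k}$. Lemma~\ref{l:marker} gives $j_0\|\vphi(g)\|\ge D(\theta^{-1})$, and (1) follows from \eqref{e:D}.

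For (2), regard $f$ as a map to $B$ with boundary classes $u_1,\dots,u_h$, so that the original $\ell(f)$ equals $\sum\|\vphi(u_j)\|$. By Lemma~\ref{l:marker}, the word $u_j'$ contains at most $\|\vphi(u_j)\|/D(\theta^{-1})$ disjoint subwords $y_2^{\pm k}$. By Lemma~\ref{l:block}, the elements $\sigma_b(u_j')$ are products of coded words, with at most $C(h+\ell(f)/D(\theta^{-1}))$ factors in all. Now apply Proposition~\ref{p:coded}, the bound $D(\alpha)\le e^{Cs}$, and \eqref{e:D}.
\end{proof}

\subsection{Two sets of relators}
A \emph{piece} between two subsets of $F_r$ is a common subword of two cyclically reduced words, one conjugate to an element of each set or to its inverse.

\begin{prop}\label{p:piece}
Let $R,R'\subset F_r\setminus\{1\}$ be finite. There are $C,c>0$ such that the following holds for every $\vphi'\in\aut$ and all $1\le s\le n$. With probability at least $1-Ce^{-cs}$, every piece between $w_n(R)$ and $\vphi'(R')$ has length at most $e^{Cs}$.
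\end{prop}

\begin{proof}
Apply Lemma~\ref{l:split} with $H=F_r$ and $\pi=\vphi'^{-1}$, and write $w_n=\alpha\sigma_b\theta$. Let $z$ be a piece coming from $u\in R^{\pm1}$ and $u'\in R'^{\pm1}$. Let $\beta\le e^{Cs}$ be a bounded cancellation constant for $\alpha^{-1}$, from the basis $X$ to the basis $b$. Delete $2\beta$ letters from each end of the reduced word $\alpha^{-1}(z)$ to obtain $z'$, which may be empty.

The image under $\alpha^{-1}$ of an axis stays within $\beta$ of the new axis and backtracks along it by at most $\beta$. So $z'$ is a subword of cyclically reduced conjugates, in the basis $b$, of both $\sigma_b\theta(u)$ and $\alpha^{-1}\vphi'(u')$.

By Lemma~\ref{l:marker} for $\theta^{-1}$, a cyclically reduced form of $\theta(u)$ contains at most $\|u\|$ disjoint subwords $y_2^{\pm k}$. By Lemma~\ref{l:block}, $z'$ is therefore a concatenation of a bounded number of coded words. On the other hand, $b$ is $\lambda$-adapted to $\vphi'^{-1}\alpha$. So Lemma~\ref{l:marker} for $\vphi'^{-1}\alpha$ shows that $z'$ contains at most $\|u'\|$ disjoint subwords $v^{\pm k}$.

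Full runs have bounded length, and each contains $v^{\pm k}$. Hence $z'$ has bounded length. Since $\alpha$ is $e^{Cs}$-Lipschitz, the bound on $|z|$ follows.
\end{proof}

\section{A combination theorem for sets of relators}

Let $S_1,\dots,S_m$ be finite sets of nontrivial cyclically reduced words. Let $B_i$ be an aspherical complex whose $2$-skeleton is the presentation complex of $\langle X\mid S_i\rangle$. Let $Y$ be the union of the $B_i$ along $\Gamma$, so that $\pi_1Y=\langle X\mid S_1,\dots,S_m\rangle$.

\begin{prop}\label{p:comb}
Let $\Lambda\ge1$ and $\veps>0$ satisfy $120\veps\Lambda^2\le1$. Suppose that:
\begin{enumerate}
\item[(a)] $\|g\|\ge\Lambda/\veps$ for every $i$ and every nontrivial $g\in\nc{S_i}$;
\item[(b)] $\Area(f)\le\Lambda h(f)+\veps\ell(f)$ for every planar map to any $B_i$;
\item[(c)] pieces between $S_i$ and $S_j$ have length at most $\Lambda$ whenever $i\ne j$.
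\end{enumerate}
Then $\Area(f)\le4\veps\ell(f)$ for every map $f$ of a disc to $(Y,\Gamma)$. In particular, $\pi_1Y$ is hyperbolic and $\pi_2Y=0$.
\end{prop}

\begin{proof}
We use induction on $V=\Area(f)$. Take a picture on the disc $\Delta$ with $V$ vertices, whose boundary word is cyclically reduced of length $\ell=\ell(f)$. Colour each vertex by the index of its relator. Call an arc \emph{mixed} if it joins vertices of different colours.

Collapse each vertex, and also $\partial\Delta$, to a marked point of a sphere. The mixed arcs fall into at most $3V$ isotopy classes. The arcs of one class span a rectangle containing no vertices. Since relators are cyclically reduced, all arcs in this rectangle run across it, and they spell a piece. By (c), there are at most $3\Lambda V$ mixed arcs.

Consider the union of the vertices and of the arcs joining vertices of the same colour. Take a regular neighbourhood of each component, and fill in every complementary disc in the interior of $\Delta$ that contains no vertex. We obtain disjoint planar surfaces $\Sigma_j$, each mapped to a single $B_i$. By minimality, the number $V_j$ of vertices in $\Sigma_j$ is the area of this planar map to $B_i$. If $\partial\Sigma_j$ crosses arcs $\ell_j$ times, then
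\[ \sum\ell_j\le6\Lambda V+\ell . \]

Call an inner boundary component of a surface $\Sigma_j$ a \emph{hole}. A hole bounds a minimal picture with at least one vertex and fewer than $V$ vertices. By induction, it crosses arcs at least $1/(4\veps)$ times, and all these arcs are mixed. Each mixed arc crosses $\bigcup\partial\Sigma_j$ exactly twice. So the total number of holes is at most $24\veps\Lambda V$.

If $\Sigma_j$ has $t_j\ge1$ holes, then (b) gives $V_j\le\veps\ell_j+2\Lambda t_j$. If $\Sigma_j$ is a disc, then its boundary word is nontrivial in $F_r$, because $V_j>0$ and $B_i$ is aspherical. In this case (a) gives $\Lambda\le\veps\ell_j$, and (b) gives $V_j\le2\veps\ell_j$. Adding up,
\[ V\le2\veps(6\Lambda V+\ell)+48\veps\Lambda^2V\le\tfrac12V+2\veps\ell . \]
Hence $V\le4\veps\ell$. This is a linear isoperimetric inequality, so $\pi_1Y$ is hyperbolic. Taking $\ell=0$ shows that every sphere can be homotoped into $\Gamma$, so $\pi_2Y=0$.
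\end{proof}

To show that the group is non-elementary, we use a weak form of Greendlinger's lemma.

\begin{lem}\label{l:green}
In the setting of Proposition~\ref{p:comb}, let $w$ be a nonempty reduced word that is trivial in $\pi_1Y$. Then $w$ has a subword of length at least $1/(12\veps)$ in common with a cyclic permutation of a relator or its inverse.
\end{lem}

\begin{proof}
Replace $w$ by a shortest nonempty subword that is trivial in $\pi_1Y$. Then $w$ is cyclically reduced. A minimal picture for $w$ has $V$ vertices, where $1\le V\le4\veps|w|$. No arc has both ends on the boundary, since it would cut off a shorter trivial subword. Thus $|w|$ arcs join the boundary to vertices.

Collapse as before, and add one more marked point next to the base point of $w$. The $|w|$ arcs fall into at most $3V$ isotopy classes. Some class has at least $1/(12\veps)$ members, and it spells the required subword.
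\end{proof}

\section{Random splittings are hyperbolic}

We now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $C_*\ge1$ and $0<\eta\le1$ so that Lemma~\ref{l:drift} and Propositions~\ref{p:iso} and~\ref{p:piece} hold, with $C=C_*$, for all the given sets and measures. Put
\[ s=\Big\lfloor\frac{\eta n}{8C_*}\Big\rfloor,\qquad\Lambda=e^{C_*s}\le e^{\eta n/8},\qquad\veps=\Lambda^2e^{-\eta n}\le e^{-3\eta n/4}. \]
Apply the lemma and Proposition~\ref{p:iso} to each $\vphi_i$. Apply Proposition~\ref{p:piece} to each pair $\vphi_i,\vphi_j$, conditioning on $\vphi_j$. All their conclusions hold outside an event of probability at most $C'm^2e^{-c'n}$, for some constants $C',c'>0$. If $c<\min(c'/4,\eta/2)$ and $m\le e^{cn}$, this probability is less than $e^{-cn}$ for large $n$.

Outside this event $D(\vphi_i)\ge e^{\eta n}$. So the complexes $B^{\vphi_i}$ associated to the sets $R_i$ satisfy hypotheses (a), (b), and (c) of Proposition~\ref{p:comb}. Also $120\veps\Lambda^2\le120e^{-\eta n/2}\le1$ for large $n$. Thus $Q$ is hyperbolic, and (2) holds because $4\veps\le e^{-cn}$.

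If the presentations $\langle X\mid R_i\rangle$ are aspherical, we may take each $B^{\vphi_i}$ to be a presentation complex. Then $Y$ is the presentation complex of $Q$. It is a $2$-complex with $\pi_2Y=0$, so it is aspherical. This proves (3).

It remains to show that $Q$ is non-elementary. The measures are finitely supported, so the relators have total length $e^{O(n)}$. By counting, there is a reduced word $u$ of length $O(n)$ that is not a subword of any cyclic permutation of a relator or its inverse. For $i=1,2$, choose a reduced word $u_i$ of length $O(n)$ that contains $u$ and begins and ends with $x_i$.

There is no cancellation in a reduced product of the words $u_1^{\pm1}$ and $u_2^{\pm1}$. So every subword of such a product that is longer than a fixed multiple of $n$ contains $u^{\pm1}$. Since $1/(12\veps)$ is exponentially large, Lemma~\ref{l:green} shows that no nonempty reduced product is trivial in $Q$. Hence $u_1$ and $u_2$ generate a free subgroup of rank two.
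\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:heeg}]
Let $j=\lfloor n/2\rfloor$. Applying $w_j^{-1}$ turns the presentation into
\[ \langle X\mid w_j^{-1}(R),\ g_{j+1}\cdots g_{2j}(R'')\rangle, \]
where $R''=R'$ if $n$ is even and $R''=g_n(R')$ if $n$ is odd. In the odd case we condition on $g_n$, which leaves finitely many possibilities for $R''$. The two automorphisms are independent, with distributions $\check\mu^{*j}$ and $\mu^{*j}$, so Theorem~\ref{T:main} applies. A presentation whose relators are part of a basis is aspherical, and applying an automorphism does not change the homotopy type of a presentation complex.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:pra}]
The initial tuple defines an epimorphism $\pi\colon F_r\to H$, whose kernel is $\nc R$ for an admissible $R$. The Nielsen moves form a symmetric generating set for a subgroup of index two in $\aut$, so their uniform distribution projects to an ample measure. After $n$ steps the tuple is $(\pi w_n(x_i))_i$.

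The relations of this tuple are the elements of $w_n^{-1}(\nc R)$. Their lengths are bounded below by Proposition~\ref{p:iso}(1) and Lemma~\ref{l:drift}, applied to $\check\mu$ with $s$ as in the proof of Theorem~\ref{T:main}. For the second statement, apply Corollary~\ref{C:heeg} to each $R'\subset X$ with $r-2$ elements.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tree}]
Let $T_0$ be the Cayley tree of $X$, so that $\|g\|_{w_nT_0}=\|w_n^{-1}(g)\|$. By Namazi, Pettet, and Reynolds \cite[Theorem 7.21]{NPR}, the trees $w_nT_0$ converge almost surely in compactified Outer space, and $\nu$ is the distribution of the limit.

Fix $N$, and choose an admissible $R$ with $N=\nc R$. Put $M(T)=\max_{v\in\mathcal V}\|v\|_T$. This is positive for every $T$, and $M(w_nT_0)\le2D(w_n^{-1})$. With $C,c$ given by Proposition~\ref{p:iso} for $\check\mu$, the set
\[ \mathcal K_s=\{T:\ \|g\|_T\ge\tfrac12e^{-Cs}M(T)\text{ for all }1\ne g\in N\} \]
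is closed. For every $n\ge s$, it contains $w_nT_0$ with probability at least $1-Ce^{-cs}$. Hence $\nu(\mathcal K_s)\ge1-Ce^{-cs}$, and $\bigcup_s\mathcal K_s$ has full measure. There are only countably many admissible sets, so the conclusion holds for all $N$ simultaneously.
\end{proof}

\end{document}
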